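# Orbifold regularity of six-dimensional Einstein limits along ADE singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a noncollapsed limit of Einstein spin six-manifolds. We prove that, apart from a set of Hausdorff dimension at most one, $X$ is a smooth orbifold near every point whose flat tangent cones carry a parallel spinor. No complex structure or special holonomy is assumed on the manifolds.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Conservation laws. 4. Higher integrability. 5. The sign of the defect. 6. Orbifold singularities.

## 1. Introduction

Let $X$ be the Gromov–Hausdorff limit of complete pointed Einstein $n$-manifolds $(M_j,p_j)$ with $|\mathrm{Ric}|\le n-1$ and $\mathrm{vol}\,B_1(p_j)\ge v>0$. By [CC, CN], $X$ is an Einstein manifold $X_{\rm reg}$ outside a closed set of codimension at least four. Outside a set of dimension at most $n-5$, every point has a tangent cone
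$$C_\Gamma=\mathbb R^{n-4}\times\mathbb R^4/\Gamma ,$$
where $\Gamma$ acts freely on $S^3$. Let $X^{\rm orb}$ be the open set where $X$ is a smooth Riemannian orbifold. The *codimension five conjecture*, cf. [HO], predicts that
$$\dim_{\mathcal H}(X\setminus X^{\rm orb})\le n-5 .$$

A flat tangent cone does not force an orbifold singularity, even for Calabi–Yau threefolds [Sz]. The singularity may be partly resolved by ALE bubbles at nearby points, and a priori their size could vanish on a Cantor set of positive measure. The closest earlier results are the following.

- The conjecture holds for $n=4$ [An, BKN, CN].
- For $n=5$, Huang and Ozuch [HO] obtain the orbifold structure outside countably many points and nowhere dense subsets of curves.
- Singular Kähler–Einstein metrics are orbifold metrics near quotient singularities. This is due to Li and Tian [LT] for projective varieties, see also [GP], and to Guenancia, Pan and Păun [GPP] for compact Kähler ones. With [DS, GKKP], it gives the conjecture for polarized Kähler–Einstein manifolds. There the orbifold chart comes from complex geometry. For the metric structure of the whole variety, see [GSS].

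We work in real dimension six, and we have to produce the chart as well. Suppose that $X_{\rm reg}$ is spin, as it is when the $M_j$ are, and fix a spin structure. It induces one on the regular part of each tangent cone. We call $p$ an *ADE point* if every tangent cone at $p$ of the form $C_\Gamma$ has a nonzero parallel spinor.

**Theorem A.** *Let $X$ be a noncollapsed limit of Einstein six-manifolds, with $X_{\rm reg}$ spin. The ADE points that do not belong to $X^{\rm orb}$ form a set of Hausdorff dimension at most one.*

**Corollary B.** *If all tangent cones of such an $X$ carry a parallel spinor, then $X$ is a smooth Einstein orbifold outside a closed set of codimension at least five.*

**Remark 1.1.** The cone $C_\Gamma$ has a parallel spinor exactly when the lift of $\Gamma$ to $\mathrm{Spin}(4)$ lies in one of the two factors $\mathrm{SU}(2)$. So all ADE groups are allowed, with arbitrary trees of bubbles. For the types $A_1$, $A_{2k}$, $E_6$ and $E_8$, every spin structure has this property.

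**Remark 1.2.** We do not prove the full conjecture. The spinor is used from Section 3 on. The dimension is used in an essential way in Section 5.

**Strategy of the proof.** The guiding picture is that the bubbles define a harmonic map $\phi$ from $\mathbb R^2$ to Kronheimer's cone of ALE metrics [Kr]. One would like to apply Almgren's theory [Al] to it. The analogous bound for stationary varifolds was recently announced in [OA], which we do not use. We never construct $\phi$. The steps are as follows.

1. Hessians of harmonic functions and a Witten spinor [Wi] define measures $\mathsf H,\mathsf B_i,\mathsf D_{ij},\mathsf N$ on $\mathbb R^2$. They stand for $|\phi|^2$, $\phi\cdot\partial_i\phi$, $\partial_i\phi\cdot\partial_j\phi$ and $|\nabla\phi|^2$. The first is modelled on the renormalized volume of [BH].
2. These measures satisfy three conservation laws, whatever the singularities of $X$ are (Proposition 3.3).
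3. Small bubbles carry little energy (Proposition 4.1). This is a hole-filling argument in the target, in the spirit of [HS].
4. The defect $\mathsf N-\operatorname{tr}\mathsf D$ is nonpositive up to a very small error (Proposition 5.1). Here we use periods and the growing balls of Jerrard and Sandier [Je, Sa].
5. A Carleman estimate gives unique continuation for the size of the bubbles (Theorem 6.1), and Theorem A follows by dimension reduction.

## 2. Preliminaries

**Convention.** From now on $n=6$. We work in small rescaled balls of $X$, with $\mathrm{Ric}=\kappa g$. Constants $C,c>0$ depend only on the noncollapsing constant and on the number of derivatives considered. All estimates are interior ones, and we shrink domains by fixed factors without comment.

Let $r_q$ be the largest $r$ such that $B_r(q)\subset X_{\rm reg}$ and $|\mathrm{Rm}|\le r^{-2}$ on $B_r(q)$. We use the following facts from [CC, CN, JN].

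**(F1)** The class of limit spaces is compact, and convergence is smooth on regular sets. A ball with almost constant volume ratio is close to a cone. A Ricci-flat limit that splits off $\mathbb R^2$ is $\mathbb R^2\times N$, where $N$ is an ALE orbifold. It is some $C_\Gamma$ if it is a cone, or if it is flat on an open set.

**(F2)** We have $\mathrm{vol}(B_r\cap\{r_q\le t\})\le Ct^4r^2$ and $\int_{B_r}|\mathrm{Rm}|^2\le Cr^2$.

**(F3)** The Poincaré inequality holds. Green functions are $O(d^{-4})$, and their gradients are $O(d^{-5})$.

By (F2), the singular set contributes nothing when we integrate by parts a vector field of size $O(r_q^{-2})$.

### 2.1. Necks and charts

We write $(y,x)$ for points of $\mathbb R^2\times\mathbb R^4$, and $D_r$ for discs in $\mathbb R^2$. Fix a small $\varepsilon_*>0$.

**Definition 2.1.** A regular point $q$ is a *neck point* if $B_{r_q/\varepsilon_*}(q)$ is $\varepsilon_*r_q$-close to a pointed ball in some $C_\Gamma$ with $\Gamma\neq1$. The *bubble size* $\mathfrak b(A)$ of a set $A$ is the supremum of $r_q$ over the points of $A$ that are not neck points.

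**Lemma 2.2.** *If $\mathfrak b(B_{2R}(p))\le\lambda$, then $r_q^2|\mathrm{Rm}|\le C(r_q/R)^c+C(\lambda/r_q)^c$ on $B_R(p)$.*

*Proof.* Put $e(q)=r_q^2|\mathrm{Rm}|(q)$. We claim that, for $A$ large and $\varepsilon_*$ small, every neck point satisfies
$$e(q)\le\tfrac12\sup\{e(q'):\ d(q,q')\le Ar_q,\ r_{q'}\ge r_q/A\}.$$
Otherwise, normalized curvature tensors converge to a nonzero tensor-valued $2$-form on $\{x\ne0\}$ which is closed, coclosed and $O(|x|^{-2})$. These first order equations extend across $\{x=0\}$. The limit is then harmonic on $\mathbb R^6$, and it vanishes by the mean value property. This proves the claim, and iterating it proves the lemma. ∎

We call $B_1(p)$ *$\lambda$-thin* if $r_p$ and $\mathfrak b(B_{C_0}(p))$ are at most $\lambda/C_0$. Here $C_0$ is a large constant and $\lambda$ is small. Put $\varrho=\max(|x|,\lambda)$. Given an exponent $b$, write $f=\mathcal O_j$ if
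$$|\partial^kf|\le C_k(\lambda/\varrho)^b\varrho^{\,j-k}\quad\text{for all }k .$$
If $f=f^0+\mathcal O_j$, where $f^0$ is bounded in every $C^k$ across $\{x=0\}$, we call $f^0$ a *smooth part* of $f$.

**Lemma 2.3.** *A thin ball has a chart onto a region $\{|x|\ge\lambda\}/\Gamma$ in which $g=g^0+\mathcal O_0$, with $b=7/4$. The rest of the ball lies within $C\lambda$ of $\{|x|=\lambda\}$.*

*Proof.* By Lemma 2.2, at scale $\varrho$ there are local charts to $C_\Gamma$ with error $e=\varepsilon'(\varrho^c+(\lambda/\varrho)^c)$, where $\varepsilon'\to0$ as $C_0\to\infty$. Their transition maps are $O(e)$-close to isometries. Glue them scale by scale, averaging equivariant affine approximations as in the Reifenberg construction [CC, I, Appendix 1]. Since $e$ is summable over dyadic scales, we get one chart with $|g-g_{\rm eucl}|\le C\varepsilon'$ and $|\partial^kg|\le C_ke\varrho^{-k}$ for $k\geq1$. The last assertion of the lemma follows from the neck condition at $|x|=\lambda$.

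Extend $g$ by local averages to an invariant metric $\hat g$ across $\{|x|\le\lambda\}$, with the same bounds. The operator $\partial^2\Delta^{-1}$ is bounded on Hölder spaces with weight $\varrho^{-a}$, $0<a<4$. A Neumann series therefore makes the coordinates $\hat g$-harmonic, by a correction with second derivatives $O(e/\varrho)$ and first derivatives $O(\varepsilon')$.

Now $\hat g$ solves the harmonic gauge Einstein equation up to an error $O(\varepsilon'\lambda^{-2})$ supported in $\{|x|\le\lambda\}$. The operator $\Delta^{-1}$ maps the weight $\varrho^{-b-2}$ to $\varrho^{-b}$. By contraction we find $h=\mathcal O_0$ such that $g^0=\hat g-h$ solves that equation exactly. Interior estimates bound $g^0$. ∎

The complement of the chart is the *core*, and we set $\varrho=\lambda$ on it. Let $\chi$ vanish on the core and equal $1$ for $|x|\ge2\lambda$. Hardy's inequalities $\|f/\varrho\|_2\le C\|\nabla f\|_2$ and $\|f\|_2\le C\|\varrho\nabla f\|_2$ hold for $f$ vanishing at $\varrho=1$. This follows from the Euclidean inequalities and the Poincaré inequality at scale $\lambda$.

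**Lemma 2.4.** *Suppose that $g=g^0+\mathcal O_0$ with $1<b<3$. After an arbitrarily small decrease of $b$, the following hold.*

*(a) Bounded solutions of $\Delta f=\mathrm{const}$ and of the Dirac equation $D\psi=0$ satisfy $f=f^0+\mathcal O_1$ and $\psi=\psi^0+\mathcal O_0$. Smooth parts are unique up to $O(\lambda^b)$ in every $C^k$. They solve the corresponding equations, including the Einstein equation, up to the same error.*

*(b) Every invariant solution for $g^0$ is within $O(\lambda^{1/2})$ of such a smooth part. In particular, we may take the coordinates $y_1,y_2$ to be harmonic functions on the whole ball.*

*(c) With this choice, put $F(y)=f^0(y,0)$. Then $\nabla^2f-\partial_iF\,\nabla^2y_i$ differs from $\chi$ times its smooth part by at most $C(\lambda/\varrho)^b\varrho/r_q$.*

*Proof.* (a) Extend $f$ or $\psi$ across $\{|x|\le\lambda\}$. The extension solves the equation for $g^0$ up to $\mathcal O_{-1}$. Subtract the potential of this error. The remaining assertions follow by interpolation, since a smooth function bounded by $\lambda^b|x|^{-C}$ is $O(\lambda^{b'})$ for every $b'<b$.

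(b) Transplant the solution to $X$ using $\chi$, and correct it by solving a Dirichlet problem. The correction is $O(\lambda)$ in $L^2$. For spinors we solve $D^2\xi=D(\chi\psi^0)$, which is coercive by the Lichnerowicz formula, and take $\psi=\chi\psi^0-D\xi$. Since $\psi\in L^2$, the inequality $\Delta|\psi|\ge-C|\psi|$ extends across the singular set by (F2). Hence $\psi$ is bounded.

(c) Let $\tilde f=F(y)+\chi(f^0-F)$. Invariance gives $f^0-F=O(|x|^2)$, so $|\Delta(f-\tilde f)|\le C(\lambda/\varrho)^b$. By (F3), $|\nabla(f-\tilde f)|\le C\lambda^b\varrho^{1-b}$. Interior estimates conclude. ∎

The proof of (a) also applies to coordinate functions. So two charts differ by a smooth map plus $\mathcal O_1$. We write $Q_r=\{|y|<r,\ \varrho<r\}$, core included.

### 2.2. Frames

From now on, the thin balls in which we take charts have a cone $C_\Gamma$ with a parallel spinor. Let $V=S(\mathbb R^2)\otimes S^+(\mathbb R^4)$ be the space of invariant spinors, and let $\gamma_i\in\mathrm{End}(V)$ be Clifford multiplication by $dy_i$.

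A *frame* consists of harmonic coordinates $y_i$, a function $w$ with $\Delta w=12$, and a linear map $\psi$ from $V$ to harmonic spinors that preserves chirality. It is an *$\varepsilon$-frame* if the smooth part $\mathbf u^0$ of $\mathbf u=(g,w,\psi)$ is $\varepsilon$-close to $(g_{\rm eucl},|y|^2+|x|^2,\mathrm{id})$ in $C^k$, for a fixed large $k$. If $C_0$ is large, frames with small $\varepsilon$ exist by Lemma 2.4.

We use the real Hilbert–Schmidt product, normalized by $|\mathrm{id}|=1$. With $F=w^0(\cdot,0)$, set
$$v_i=\nabla y_i,\quad Y_i=\nabla^2y_i,\quad \Psi=\nabla\psi,\quad Z=(Y_1,Y_2,\Psi),\quad U=\nabla^2w-2g-\partial_iF\,Y_i .$$
Then $|Z|\le C/r_q$. For any such quantity $T$, let $T^0$ be its value on $\mathbf u^0$, and put $\delta T=T-\chi T^0$. Push forward by $y$ to define the measures
$$\mathsf H=\tfrac1{16}|\delta U|^2,\qquad \mathsf B_i=-\tfrac14\langle\delta U,\delta Y_i\rangle,\qquad \mathsf D_{ij}=\langle\delta Y_i,\delta Y_j\rangle,\qquad \mathsf N=4|\delta\Psi|^2 .$$
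The matrix formed by $\mathsf H,\mathsf B_i,\mathsf D_{ij}$ is positive semidefinite. We write
$$\mathsf D=\mathsf D_{ii},\qquad \nu=\mathsf N+\mathsf D,\qquad\sigma=\mathsf N-\mathsf D,\qquad \eta=\varepsilon+\lambda^c .$$

A frame can be *recentred* at any point of the axis and any scale $r\ge C\lambda$. We change $y$ affinely, multiply $\psi$ by a constant matrix, and subtract from $w$ an affine function of $y$. This does not change $U$, and it gives a $C\varepsilon$-frame after rescaling. If we also add to $w$ a harmonic function of size $O(\eta)$, we get a $C(\varepsilon r+\lambda^{1/2})$-frame.

## 3. Conservation laws

### 3.1. Three exact identities

Let $(z_0,z_1,z_2)=(w,y_1,y_2)$, $v_0=\nabla w$ and $Y_0=\nabla^2w-2g$. The indices $k,l$ run over $0,1,2$. Let $G^{ij}=\delta_{ij}$, $G^{0i}=2y_i$ and $G^{00}=4w$. Set
$$P_{kl}=\langle v_k,v_l\rangle-G^{kl},\qquad\beta_i=v_i\psi-\psi\gamma_i,\qquad\mathcal P=(P,\beta,\psi^*\psi-1,\kappa),$$
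and $u=w-|y|^2$, $U'=Y_0-2y_iY_i$. For $f\in C_c^\infty(D_1)$ consider
$$\begin{aligned}
I_1&=\tfrac1{16}\partial_if\,|U'|^2-\tfrac12f\langle U',Y_i\rangle,\\
I_2&=f\,(|Y_1|^2+|Y_2|^2+4|\Psi|^2)-\tfrac12\partial_if\langle U',Y_i\rangle,\\
I_3&=\partial_jf\langle Y_i,Y_j\rangle-2\partial_if\,|\Psi|^2 .
\end{aligned}$$
We need the next statement for arbitrary smooth fields $\mathbf u$ too. So we record their errors
$$\mathbf E(\mathbf u)=(\mathrm{Ric}-\kappa g,\ \operatorname{tr}Y_k,\ D\psi).$$

**Proposition 3.1.** *Each $I_m$ can be completed to a compactly supported quadratic form $\mathcal B$ in $(Y_k,\Psi,\mathcal P)$, with coefficients smooth in $(z,v,\psi)$, by adding terms that contain a factor $u$ or $\mathcal P$, in such a way that*
$$\int\mathcal B=\int\mathcal K(\mathbf u)\cdot\mathbf E(\mathbf u).$$
*Here $\mathcal K$ is a differential expression that vanishes on the flat model.*

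*Proof.* Assume first that $\mathbf E=0$ and $\kappa=0$. Put $\mu_{kl}=\langle Y_k,Y_l\rangle$ and $\pi=|\psi|^2-1$. Then
$$\operatorname{div}Y_k=0,\qquad\Delta P_{kl}=2\mu_{kl},\qquad D\Psi=0,\qquad\Delta\pi=2|\Psi|^2,\qquad D\beta_i=-2\Psi(v_i).$$

*The form $I_1$.* In the variables $z$, define
$$\mathcal L_m=G^{kl}\partial_k\partial_l+2m\partial_0,\qquad\operatorname{div}_m\xi=G^{kl}\partial_k\xi_l+2m\xi_0 .$$
Differentiating $G$ gives $\mathcal L_6\partial_k=\partial_k\mathcal L_4$ and $\operatorname{div}_6\mathcal L_4=\mathcal L_4\operatorname{div}_4$. Suppose that $\operatorname{div}_4\xi=0$, and let $\xi'=\mathcal L_4\xi$. On functions of $z$ we have $\Delta=\mathcal L_6+P_{kl}\partial_k\partial_l$. Hence
$$2\int\partial_k\xi_l\,\mu_{kl}=\int P_{kl}\,\partial_k\xi'_l+\int P*P=\int\operatorname{div}(\xi'_lv_l)+\int P*P=\int P*P .$$
For $\xi=a_j\,dy_j+a_0\,du$, one has $\operatorname{div}_4\xi=\partial_ja_j+4\partial_u(ua_0)$ in the variables $(y,u)$. Take
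$$\xi=-4f\,(u\omega)'\,dy_i+\partial_if\,\omega\,du,$$
where $\omega(u)$ has compact support and equals $u$ near $0$. Then $\partial_k\xi_l\,\mu_{kl}=16I_1$ modulo multiples of $u$.

*The forms $I_2$ and $I_3$.* In an orthonormal basis $e_a$, put
$$S_{ab}=\langle\Psi_a,\Psi_b\rangle,\qquad J_k(\xi)=\langle\Psi_a,\xi\cdot Y_k(e_a)\psi\rangle,\qquad s_k=Y_k(e_a)\Psi_a=D(\Psi(v_k)).$$
The Ricci identity gives
$$\begin{aligned}
\operatorname{div}J_k&=2\langle\Psi_a,R(v_k,e_a)\psi\rangle-2\langle Y_k,S\rangle,\\
\big(\operatorname{div}(2S-|\Psi|^2g)\big)(v_k)&=-2\langle\Psi_a,R(v_k,e_a)\psi\rangle .
\end{aligned}$$
So $\mathcal J_k=J_k+2Sv_k-|\Psi|^2v_k$ satisfies
$$\operatorname{div}\mathcal J_1=\operatorname{div}\mathcal J_2=0,\qquad\operatorname{div}\mathcal J_0=-8|\Psi|^2.\tag{3.1}$$

Write $\equiv$ for equality modulo divergences of terms $\mathcal P*(Y_k,\Psi)$. The Clifford relations give $J_k(v_i)=\langle s_k,v_i\psi\rangle-Y_k(v_i,\nabla\pi)$, and then
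$$\operatorname{div}\langle Y_k\psi,\beta_i\rangle=2\langle s_k,\beta_i\rangle+(1+\pi)\mu_{ki}-2J_k(v_i)-Y_k(v_i,\nabla\pi).$$
Moreover $\langle s_k,\beta_i\rangle\equiv-2S(v_k,v_i)$ and $-Y_k(v_i,\nabla\pi)\equiv\pi\mu_{ki}\equiv|\Psi|^2P_{ki}$. Therefore
$$\mathcal J_k(v_i)\equiv\tfrac12\mu_{ki}-|\Psi|^2G^{ki}.$$
Let $\tilde f$ be $f$ times a cutoff function of $u$. Testing (3.1) for $\mathcal J_i$ with $\tilde f$ gives $I_3$. Testing $\mathcal J_0$ with $\tilde f$ and $\mathcal J_j$ with $-2y_j\tilde f$, and adding, gives $I_2$.

*General fields.* The last two identities come from divergences of quadratic currents. So every new term contains a factor $Y_k,\Psi$ or $\mathcal P$. In the first identity, the new Ricci term is $\int\partial_k\xi_l\,\mathrm{Ric}(v_k,v_l)$. The contracted Bianchi identity, tested with $\xi_lv_l$, turns it into $\int\mathrm{Ric}*(Y_k,P)$. Finally, linearize the identity in $z_k$ at the flat model. This shows that the coefficient of $\operatorname{tr}Y_k$ is harmonic there, and so it is zero, having compact support. ∎

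### 3.2. Faster decay

**Lemma 3.2.** *Lemma 2.3 holds with some $b>2$.*

*Proof.* The tensor $h=\hat g-g^0$ solves the linearized harmonic gauge equation with a source $\Sigma=O(\lambda^{7/2}\varrho^{-11/2})$. Thus $M=\int\Sigma\,dx=O(\lambda^2)$ and $\int|x||\Sigma|\,dx=O(\lambda^3)$. We claim that smooth averages of $M$ at scale $K\lambda$ are $O(K^{-3/4}\lambda^2)$, for $K\le\lambda^{-1/20}$.

Recentre at that scale, so that now $\lambda=1/K$ and $\varepsilon\le C\lambda^{10}$. We have $\|Z\|_2\le C\lambda$, while $U'$, $\mathcal P$ and $uZ$ are $O(\lambda^{7/4})$ in $L^2$. The identity for $I_2$ gives $\int|Z|^2\le C\lambda^{11/4}$.

Next test $\Delta P_{ij}=2\mu_{ij}+O(\kappa)$ with a bump function. The functions $y_i$ differ from the harmonic coordinates of $\hat g$ by functions whose Laplacian is $O(\lambda^3)$ in $L^1$. So the horizontal part of $M$ is $O(\lambda^{11/4})$ as a distribution. Test the gauge condition with the Laplacian of $x$ times a bump function. This shows that the vertical part of $M-\frac12(\operatorname{tr}M)g$ is $O(\lambda^3)$. The mixed part of $M$ vanishes by invariance, and the claim follows.

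Now estimate the potential of $\Sigma$ at distance $\varrho$ from the axis. Expand the kernel to first order in $x$, and use the claim with $K=(\varrho/\lambda)^{1/20}$. The result is $O((\lambda/\varrho)^{2+c})$. The difference between $h$ and this potential is smooth, and we add it to $g^0$. The small losses of exponent in Lemma 2.4 do not affect this argument. ∎

We fix $b\in(2,3)$. Then $\int|\mathcal O_0|^2\le C\lambda^4$, and the region $\varrho\ge\sqrt\lambda$ contributes only $O(\lambda^{4+c})$. By Lemma 2.4, two $\varepsilon$-frames with the same $y$ give tensors $\delta Y_i$ and $\delta U$ that agree up to $O(\eta\lambda^2)$ in $L^2$. We use this whenever we compare frames.

### 3.3. Removing the smooth part

**Proposition 3.3.** *For an $\varepsilon$-frame, $(\mathsf H+\nu)(D_1)\le C\lambda^4$. The equations*
$$\partial_i\mathsf H=2\mathsf B_i,\qquad\Delta\mathsf H=\nu,\qquad\partial_j\mathsf D_{ij}=\tfrac12\partial_i\mathsf N\tag{3.2}$$
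*hold against any test function $f$, with an error at most $C\eta\lambda^4\|f\|_{C^k}$.*

*Proof.* The bound on $\mathsf H$ follows from Lemma 2.4(c). Put $E=\lambda^4+\nu(D_2)$ and $\mathbf v=\chi(\mathbf u-\mathbf u^0)$. A dot denotes linearization at $\mathbf u^0$ in the direction $\mathbf v$. Define
$$\mathcal T=\mathbf E(\mathbf u^0)+\dot{\mathbf E},\qquad\mathsf q(y)=\int(\chi\,\delta Z-\dot Z)\,dx .$$
The Ricci component of $\mathcal T$ is $O(\lambda^{2b}\varrho^{-2b-2})$. Let $\mathsf m_0,\mathsf m_1$ be its moments of order zero and one in $x$. The other components of $\mathcal T$, and the integrand of $\mathsf q$, are $O(\lambda^{2b}\varrho^{-2b-1})$. So all higher moments are $O(\lambda^4)$. Call a distribution *controlled* if it is $O(E)$ against $C^k$ functions.

Suppose that an identity $\int\mathcal I=\int\mathcal K\cdot\mathbf E$ holds for all smooth fields. Linearize it at $\mathbf u^0$, and subtract the result from the identity on $X$. This gives
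$$\int_X\mathcal I-\int\big(\mathcal I(\mathbf u^0)+\dot{\mathcal I}\big)=-\int\mathcal K(\mathbf u^0)\cdot\mathcal T+O(\lambda^{4+c}).\tag{3.3}$$
Let $\mathcal I$ be at most quadratic in $(Z,U)$, with coefficients depending on $(z,v,\psi)$. By Taylor's formula, the left side is the pairing of $\mathsf q$ with $\partial_Z\mathcal I(\mathbf u^0)|_{x=0}$, plus $O(E)$. We may also use, in a first order identity, a test tensor of the chart that vanishes on the axis. Indeed, cutting it off by $\chi$ costs $\int_{\varrho\le2\lambda}|Z|\le CE$.

We now show that $\mathcal T$ and $\mathsf q$ are controlled. Capital indices are vertical. Invariant tensors on the axis have no component with exactly one vertical index.

1. The weak form of $\Delta z_k$ does not involve $Z$. This controls the components $\operatorname{tr}Y_k$ of $\mathcal T$.
2. Test the contracted Bianchi identity with $fx^Ax^B\,dy_i$ and $fx^Ax^B\,dx^C$. This controls $\mathsf m_1$, except for the part of $\int x^A\mathcal T_{Bi}$ that is skew in $A,B$.
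3. Test $\operatorname{div}Y_i=\mathrm{Ric}(v_i)+d\Delta y_i$ with $fx^A\,dx^B$. The skew part controls the rest of $\mathsf m_1$. The symmetric part then controls the vertical components of $\mathsf q^{Y_i}$.
4. The horizontal components of $\mathsf q^{Y_i}$ are controlled by the weak form of $2Y_i(v_j,v_m)=v_jP_{im}+v_mP_{ij}-v_iP_{jm}$.
5. The zeroth moment of the Dirac component of $\mathcal T$ is $-e_a\mathsf q^\Psi_a$, up to controlled terms. Test $D\Psi_a=\nabla_aD\psi+\frac12\mathrm{Ric}(e_a)\psi$ with fields linear in $x$. This controls $e_B\mathsf q^\Psi_a-\delta_{Ba}e_{a'}\mathsf q^\Psi_{a'}$. Choosing $B\ne a$ controls $\mathsf q^\Psi$.
6. Bochner's formula for $P_{ij}$ now controls the horizontal part of $\mathsf m_0$. The Bianchi identity, tested with $fx^A\,dx^B$, controls the vertical part of $\mathsf m_0-\frac12(\operatorname{tr}\mathsf m_0)g$. So $\mathsf m_0$ is controlled.

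Apply (3.3) to Proposition 3.1. Both $\mathcal K(\mathbf u^0)$ and $(Y_k,\Psi,\mathcal P)^0$ are $O(\varepsilon)$. Hence $\mathcal B$, evaluated on $\delta(Y_k,\Psi,\mathcal P)$, has integral $O(\eta E)$.

We have $|u|\le C(\eta+\varrho^2)$, $U'=U+O(\varepsilon)Y$ and $\|\varrho\,\delta Z\|_2^2\le\lambda^cE$. Also $\nabla\mathcal P$ is linear in $(Y_k,\Psi)$, so Hardy's inequality gives $\|\delta\mathcal P\|_2\le C\eta\sqrt E$. Thus the terms added to $I_m$ contribute $O(\eta E)$. This proves (3.2) with error $C\eta E$.

The identity for $I_2$ now gives
$$\nu(D_{1/2})\le C\lambda^2\sqrt E+C\eta E .$$
The same holds after recentring at any scale $r\ge C\lambda$, and $\nu(D_{C\lambda})\le C'\lambda^4$ by (F2). The absorption lemma [Si, §2.8] gives $\nu(D_{1/2})\le C\lambda^4$. ∎

### 3.4. Two complements

On the axis, $\beta_i^0=\psi^0T_i(y)$ with $T_i=O(\varepsilon)$. Put $\beta_i'=\beta_i-\psi T_i(y)$. Its smooth part vanishes on the axis, and so
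$$\nabla\delta\beta'_i=\delta Y_i\,\psi+v_i\,\delta\Psi-\delta\Psi\,\gamma_i+O\big(\varepsilon|\delta\Psi|+\varepsilon(\lambda/\varrho)^b\big).\tag{3.4}$$

**Lemma 3.4.** *There is $a>0$ such that $\int_{Q_1}(\varrho/\lambda)^a|\delta Z|^2\le C\lambda^4$.*

*Proof.* Take $0<a<2b-4$. The functions $|x|^a$ and $|x|^{a+2}$ are $A_2$ weights. So for $\xi$ supported in $\{C\lambda\le|x|\}\cap Q_2$, the Calderón–Zygmund and Hardy inequalities give
$$\int\varrho^a|\xi|^2\le C\int\varrho^{a+2}|D\xi|^2,\qquad\int\varrho^a|\nabla\xi|^2\le C\int\varrho^a|D\xi|^2 .$$
Apply the first to a cutoff of $\delta\Psi$, which satisfies $D\delta\Psi=\mathcal O_{-1}$. Then apply the second to a cutoff of $\delta\beta'$, which satisfies $D\delta\beta'=O(|\delta\Psi|)+\mathcal O_0$. The cutoff errors are bounded by Proposition 3.3 and Hardy's inequality. By (3.4), this bounds $\delta Y$. ∎

Let $h(y,r)$ be the average of $\mathsf H$ against a radial decreasing bump at scale $r$, computed in the recentred frame. The second equation in (3.2) gives
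$$c\,\nu(D_{r/2}(y))-\eta_r\lambda^4\le h(y,2r)-h(y,r)\le C\nu(D_{2r}(y))+\eta_r\lambda^4,\tag{3.5}$$
where $\eta_r=C(\varepsilon r+(\lambda/r)^c)$. These errors are summable over dyadic scales, and $0\le h\le C\lambda^4$. Hence
$$\nu(D_r(y))\le C\lambda^4/\log(1/r).\tag{3.6}$$
In particular, as $\lambda\to0$, every limit at scale $\lambda$ is a product $\mathbb R^2\times N$.

**Lemma 3.5.** *We have $\mathfrak b(Q_1)^4\le C\,\mathsf H(D_2)+C\eta\lambda^4$.*

*Proof.* We may assume $\mathfrak b(Q_1)^4\ge\eta\lambda^4$. Choose a point $q$ which is not a neck point and almost maximizes $d(q,\partial Q_{3/2})^2r_q^4$. Put $\mu=r_q$. Then there is $r\ge c\sqrt\eta$ such that $B_r(q)$ is thin with bubble size $O(\mu)$, and $r^2\mu^4\ge c\,\mathfrak b(Q_1)^4$.

Work in $B_r(q)$. The limit $N$ at $q$ is not flat. So no function has Hessian $2g$ on an open subset of $\mathbb R^2\times N$, because a Ricci-flat four-dimensional cone is flat. By compactness, $h(y(q),K\mu)\ge c\mu^4$ for each fixed large $K$ and all small $\lambda$, with $c$ independent of $K$. Summing (3.5) gives $h(y(q),r)\ge c\mu^4/2$. ∎

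## 4. Higher integrability

**Proposition 4.1.** *There is $\theta>0$ such that $\int_{Q_1}(\lambda/r_q)^\theta|\delta Z|^2\le C\lambda^4$.*

### 4.1. Heavy points and harmonic one-forms

Fix a small $\vartheta$. For $r\le\lambda$, call $q$ *$r$-heavy* if $r_q\le r$ and
$$\int_{B_{r'}(q)}|Z|^2\ge\vartheta\,r\,r'^3\quad\text{for some }r'\in[r,\lambda/\vartheta].$$
Let $n(r)$ be the number of $r$-balls needed to cover these points. By (F2), half of the energy above lies in $\{r_q\ge c_\vartheta r\}$, and $B_{r'}\cap\{r_q\le r\}$ is covered by $C(r'/r)^2$ balls of radius $r$. Therefore
$$r^4n(r)\le C_\vartheta\int_{c_\vartheta r\le r_q\le2\lambda/\vartheta}\frac r{r_q}\,|Z|^2 .\tag{4.1}$$

Suppose that $r_q\le r$ and $q$ is not $r$-heavy. Telescoping the Poincaré inequality shows that $\mathcal P$ is small on average in $B_r(q)$, and that $y$ almost splits this ball.

For one fixed $\vartheta$, let $r^*_q$ be the largest $r$ for which $q$ is $r$-heavy, and $r_q^*=r_q$ if there is none. For $0\le\theta\le\frac12$, (4.1) and (F2) give
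$$\int_{r_q\le\lambda}r_q^{-\theta}\,\frac{r^*_q}{r_q}\,|Z|^2\le C\int_{r_q\le C\lambda}r_q^{-\theta}|Z|^2.\tag{4.2}$$
Both (4.1) and (4.2) hold over any subset of the disc, if we enlarge it by $C_\vartheta\lambda$ on the right side.

**Lemma 4.2.** *If $r_q\le t\le\lambda$ and $\Xi$ is a bounded $1$-form on $B_t(q)$ killed by the Hodge Laplacian, then*
$$|d\Xi|(q)\le C\,\frac{r_q^*}{r_q}\,\frac{\sup|\Xi|}t .$$

*Proof.* Let $m(r)=r^{-1}\inf\sup_{B_r(q)}|\Xi-df|$, the infimum being over functions with constant Laplacian. Then $m(r/2)\le2m(r)$, and $|d\Xi|(x)\le Cm(r)\,r/r_x$ on $B_{r/2}(q)$. It suffices to prove $m(r_q^*)\le Cm(t)$ when $r_q^*\le t$.

By volume monotonicity, all but boundedly many dyadic balls with radius in $[r_q^*,t]$ are very close to a ball in some $C_{\Gamma'}$, centred on the axis. So we need only treat an interval $[r_-,r_+]$ of such radii, with a constant independent of its length.

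We first show that $\mathfrak b(B_r(q))\le Cr(r_-/r)^{c}$ on this interval. Suppose that $q'\in B_r(q)$ is not a neck point, and that $\mu=r_{q'}$ exceeds this bound. We have $r^{-4}\int_{B_{Cr}}|Y|^2\le Cr_-/r$. If $c$ is small, $Y$ and its derivatives are therefore smaller than a high power of $\mu/r$ on $\{r_x\ge\mu^3/r^2\}$. By (F1), $|\mathrm{Rm}|\ge c\mu^{-2}$ on a ball of radius $c\mu$ near $q'$.

Move this ball to the fibre of $q$ by the flow of a constant combination of the $v_i$. This flow preserves volume. By (F2), most trajectories avoid $\{r_x\le\mu^3/r^2\}$, and $|\mathrm{Rm}|$ is almost constant along them. We obtain $x$ with $|y(x)-y(q)|\le\mu$, $r_x\approx\mu$ and $r_x^2|\mathrm{Rm}|\ge c$. This contradicts the closeness to $C_{\Gamma'}$ at scale $\max(\mu,d(x,q))$.

By Lemma 2.2 and (F2), it follows that
$$\omega(r):=r^{-3}\int_{B_r(q)}|\mathrm{Rm}|/r_x\le C(r_-/r)^c+C(r/r_+)^c .$$
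Discard boundedly many scales at both ends, so that the dyadic sum of $\omega$ is small. Choose $x_r\in B_r(q)$ with $r_{x_r}\ge r/4$. Since $\Delta|d\Xi|\ge-C|\mathrm{Rm}||d\Xi|$, (F3) gives
$$|d\Xi|(x_r)\le Cm(r_+)+C\Big(\sum\omega\Big)\max m .$$
On the other hand, for a small fixed $s$,
$$m(sr)\le\tfrac12m(r)+C|d\Xi|(x_{sr}).$$
On $C_{\Gamma'}$ this is Taylor's formula. It persists nearby by compactness, since the supremum of $|\Xi-df|$ is bounded by its mean. The two inequalities give $\max m\le Cm(r_+)$. ∎

### 4.2. Quantities that are linear in the energy

Let $\alpha=\psi^*\Psi$. Let $\mathcal A$ be the collection of $1$-forms consisting of the entries of $\alpha$, $dP_{ij}$ and $d(\psi^*v_i\psi)$. On the axis, $\mathcal A^0=a_i(y)\,dy_i$. Put
$$\mathcal A'=\mathcal A-\chi\mathcal A^0-(1-\chi)a_i\,dy_i .$$

**Lemma 4.3.** *At a point $q$ with $r_q=t$,*
$$t^k|\nabla^k\mathcal A'|\le C_k\lambda+C_k\int\frac{(r_x^*/r_x)\,(\varrho/\lambda)^2\,|\delta Z|^2(x)}{(t+d(q,x))^4\,(\min(t,\lambda)+r_x)}\,dx .$$

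*Proof.* The functions $P_{ij}$, $\psi^*\psi$ and $\psi^*v_i\psi$ have Laplacian $Z*Z+O(\kappa)$. Subtract their transplanted smooth parts, as in Lemma 2.4(c). The remaining source is at most $C(\varrho/\lambda)^2|\delta Z|^2+C(\lambda/\varrho)^2$. The gradient bound in (F3) gives the estimate for their differentials.

It remains to treat $\alpha_T=\langle\Psi,\psi T\rangle$ with $T$ skew. When $\kappa=0$, the Ricci identity gives
$$\Delta\alpha_T(e_a)=4\nabla_b\langle\Psi_a,\Psi_bT\rangle-2\langle\nabla_a\Psi,\Psi T\rangle .$$
Since $D\Psi=0$, we have $2\langle\nabla_a\Psi,\Psi T\rangle=\sum_{b\ne a}\nabla_b\langle e_ae_b\Psi,\Psi T\rangle$. So $\Delta\alpha_T=d^*\Pi$, where $\Pi$ is a $2$-form quadratic in $\Psi$. In general we obtain
$$\Delta\alpha'_T=d^*(\delta\Pi)+O\big((\lambda/\varrho)^b/r_x\big).$$
Pair a cutoff of this equation with the Green potential $\Xi$ of a unit bump $1$-form supported in $B_{t/2}(q)$. By Kato's inequality, $|\Xi|\le C(t+d)^{-4}$. Bound $d\Xi$ by Lemma 4.2 where $r_x\le c\min(t,\lambda)$, and by interior estimates elsewhere. The remaining terms, including those from the cutoff, give $O(\lambda)$. Interior estimates turn this weak bound into the pointwise one. ∎

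### 4.3. The flux through a neck

Rescale so that the scale $t$ under consideration is $1$. Suppose that a region is $\varepsilon_1$-close to $D_1\times\{\frac14\le|x|\le4\}/\Gamma'$, with $\Gamma'\ne1$, and that $|\mathcal P|+|Z|\le\varepsilon_1$ there.

The Jacobi operator of $S^3/\Gamma'$ is invertible. So each fibre of $y$ contains a unique nearby hypersurface $S_y$ of mean curvature $3$. Let $\mathbf n$ be its normal in the fibre. Let $z(y)$ be the $C^k$ norm of $Z$ near $S_y$, and $a(y)$ the $C^1$ norm there of the restriction of $\mathcal A$ to the fibre.

**Lemma 4.4.** *With $P=P_{11}+P_{22}$, there is a vector field $B$ on the disc such that $|B|\le Cz$ and*
$$\int_{S_y}\partial_{\mathbf n}(4\pi+P)=\operatorname{div}B+O(\varepsilon_1a+z^2+|\kappa|).$$

*Proof.* Horizontal transport changes the fibre metric at rate $O(z)$. Hence it preserves $S_y$ and $\mathbf n$ up to $O(z)$. So an integral over $S_y$ of $\nabla_{v_i}Z$, with coefficients built from $v,\psi,\mathbf n$, equals $\operatorname{div}B+O(z^2)$ for some $B=O(z)$.

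Split $\psi=\psi^++\psi^-$ by the chirality of the fibre. The group $\Gamma'$ has no invariants in $S^-$, so $\psi^-=O(z)$. The remark above therefore applies to $\nabla_{v_i}\psi^-$ too. Write $\approx$ for equality of integrals over $S_y$ modulo the right side of the lemma.

Let $e_A$ be tangent to $S_y$, and let $e_i$ be horizontal. The Dirac equation gives
$$\tfrac12\partial_{\mathbf n}\pi=-\langle\Psi_A,\mathbf n\,e_A\psi\rangle-\langle\Psi_i,\mathbf n\,e_i\psi\rangle .$$
The $S^-$ component of $\nabla\psi^+$ is $\frac12\sum\langle\nabla e_j,e\rangle\,e_j\,e\,\psi^+$, summed over a vertical basis $e$. In horizontal directions its coefficients are $O(a+z^2)$, as one sees by expanding $d(\psi^*v_j\psi)$. Since $\sum_i\langle\nabla_{v_i}v_i,\mathbf n\rangle=\frac12\partial_{\mathbf n}P$, we get
$$-\langle\Psi_i,\mathbf n\,e_i\psi\rangle\approx\tfrac14\partial_{\mathbf n}P .$$

On the round $S^3/\Gamma'$, the $\mathrm{End}(V)$-valued form $\varsigma(e)=\mathbf n\,e$ satisfies $d\varsigma(e_A,e_B)=2e_Ae_B$ and $d^*d\varsigma=4\varsigma$. Also $d\alpha=\psi^*R\psi+O(z^2)$, and the anti-self-dual curvature of the fibre acts trivially on $\psi^+$. With $K$ the sectional curvature, the first Bianchi identity gives
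$$-\langle\Psi_A,\mathbf n\,e_A\psi\rangle\approx-\langle\alpha,\varsigma\rangle\approx-\tfrac14\langle d\alpha,d\varsigma\rangle\approx\tfrac14\sum_{A<B}K_{AB}.$$
By the Einstein equation, $\sum_{A<B}K_{AB}=\sum_iK_{i\mathbf n}+K_{12}+O(\kappa)$. By the Ricci identity, $K_{12}\approx0$ and $\sum_iK_{i\mathbf n}\approx\frac12\nabla^2P(\mathbf n,\mathbf n)$. Finally $\Delta P=O(z^2+|\kappa|)$ gives $\nabla^2P(\mathbf n,\mathbf n)\approx-3\partial_{\mathbf n}P$.

Altogether $\frac12\partial_{\mathbf n}\pi\approx(\frac14-\frac38)\partial_{\mathbf n}P$, as claimed. ∎

*Proof of Proposition 4.1.* We choose $\varepsilon_1$, then $\varepsilon_2$, then a new heaviness threshold $\vartheta'$, and finally $\theta$. Constants $C_1$ may depend on the first three, and constants $C$ on none of them. Let $\zeta(y)$ be a cutoff function, and put
$$I=\int_{r_q\le\lambda}\zeta^4(\lambda/r_q)^\theta|Z|^2 .$$
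Even without $\zeta$, this is $O(\lambda^2)$ by (F2).

For dyadic $t\le\lambda$, consider all hypersurfaces $S_y$ of radius $t$ as in Lemma 4.4. They form a surface with a local diffeomorphism to the disc. On it we define $f=\zeta^2f_1f_2$ as follows.

- The factor $f_1$ is a cutoff, at the value $\varepsilon_2$, of the integral of $|\mathrm{Rm}|^2$ over the $t/2$-neighbourhood of $S_y$ in its fibre. In rescaled units, $|\nabla f_1|\le C_1z$.
- The factor $f_2$ is a Lipschitz cutoff that vanishes within $10t$ of the $t$-heavy points.

By (F1), on the support of $f$ the space is very close to a flat cone. So this support is compact. Moreover, the $S_y$ enclose disjoint regions of diameter $O(t)$.

Let $e(y)$ be the integral of $|Y|^2+4|\Psi|^2$ over the enclosed region. Multiply
$$\Delta(4\pi+P)=2|Y|^2+8|\Psi|^2+O(\kappa)$$
by $f^2$, integrate, and use Lemma 4.4. In rescaled units, Cauchy–Schwarz gives
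$$\int f^2e\le C\int_{\operatorname{supp}f}\big(|\nabla f|^2+f^2(z^2+|\kappa|)\big)+C\varepsilon_1\int f^2a.\tag{4.3}$$

Return to the original units, multiply by $(\lambda/t)^\theta$, and sum over $t$. By interior estimates and (4.1), the first term on the right contributes at most $C_1(I+\lambda^4)$. By Lemma 4.3 and (F2), the last term at scale $t$ is at most $C\varepsilon_1$ times
$$t^3\lambda+\int\Big(\frac t{t+r_x}\Big)^3\frac{r_x^*}{r_x}\Big(\frac\varrho\lambda\Big)^2(\zeta^4+\lambda^2)\,|\delta Z|^2 .$$
Here and in (4.1) we move the cutoff using $\zeta(y)^4\le C\zeta(y')^4+C|y-y'|^4$. By (4.2), these terms sum to at most $C\varepsilon_1\theta^{-1}(I+\lambda^4)$.

Now fix $q$. By volume monotonicity, for all but $C_1$ of the dyadic $t\in[r_q,\lambda]$, one of two things holds. Either $q$ is enclosed by some $S_y$ with $f_1=f_2=1$, or $q$ lies within $Ct$ of a $t$-heavy point. The points of the second kind have energy at most $Ct^4n(t)$, which (4.1) controls. Since
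$$\sum_{r_q\le t\le\lambda}(\lambda/t)^\theta\ge c\,\theta^{-1}\big((\lambda/r_q)^\theta-2\big),$$
we obtain
$$c\,\theta^{-1}I\le(C_1+C\varepsilon_1\theta^{-1})I+C_1\theta^{-1}\lambda^4 .$$
With $\varepsilon_1$ and then $\theta$ small, this proves the proposition. ∎

For $t<1$, let $\nu_t$ be the part of $\nu$ coming from points with $r_q/\lambda\notin[t,1/t]$. Lemma 3.4 and Proposition 4.1 give
$$\nu_t(D_1)\le Ct^c\lambda^4.\tag{4.4}$$

## 5. The sign of the defect

**Proposition 5.1.** *Let $L=\log(1/\lambda)$. For $f\ge0$ supported in $D_1$, with $\|f\|_{C^1}\le1$,*
$$-C(\varepsilon+L^{-1})\lambda^4\le\int f\,d\sigma\le C(\varepsilon+L^{-1-c})\lambda^4 .$$

The exponent $1+c$ on the right is what unique continuation will require.

### 5.1. The defect lives on few small discs

We start with some linear algebra. Where $\mathcal P$ is small,
$$\Big|\Psi+\tfrac12\sum_jY_j\psi\gamma_j\Big|+\sum|Y_iv_j|\le C\Big(|\psi^*\Psi|+\sum|Y_i\psi+v_i\Psi-\Psi\gamma_i|+|\mathcal P||Z|\Big).\tag{5.1}$$
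To see this, suppose that the right side vanishes. Then $\psi$ is an isometry onto $S^+$, and $\Psi$ takes values in $S^-$. The $S^+$ component of the second equation gives $Y_iv_j=0$. Its $S^-$ component says that $\Psi+\frac12\sum Y_j\psi\gamma_j$ intertwines $v_i$ and $\gamma_i$. This map also preserves six-dimensional chirality. So it takes values in $S^+$, and therefore it is zero. In that case $4|\Psi|^2=|Y|^2$.

Choose $A$ so that (4.4) gives $\nu_t(D_1)\le L^{-2}\lambda^4$ for $t=L^{-A}$. For $A'\gg A$, let
$$\mathcal Z=\{y:\ \nu(D_{L^{A'}\lambda}(y))\ge L^{-A'}\lambda^4\}.$$
This set is covered by $L^C$ discs of radius $L^C\lambda$. We claim that
$$|\sigma|(D_1\setminus\mathcal Z)\le C(\varepsilon+L^{-2})\lambda^4.\tag{5.2}$$

We need only consider points outside $y^{-1}(\mathcal Z)$ with $L^{-A}\le r_q/\lambda\le L^A$. There $\lambda|\delta Z|+|\delta\mathcal P|\le L^{-A'/3}$, by interior estimates and (F3). Apply (5.1) to $\delta Z$ and use (3.4). The density of $|\sigma|$ is then at most
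$$C|\delta Z|\big(|\alpha'|+|\nabla\delta\beta'|+\varepsilon(\lambda/\varrho)^b+(\varepsilon+L^{-2})|\delta Z|\big).$$
By Lemma 4.3, on this region $\alpha'$ is $O(\lambda)$ plus a term of $L^1$ norm $L^{CA}\lambda^5$.

A cutoff of $\delta\beta'$ has rough Laplacian $O(|\delta Z|^2)+\mathcal Q$, where $\|\varrho\mathcal Q\|_2\le C\eta\lambda^2$. By Hardy's inequality, the potential of $\mathcal Q$ has gradient $O(\eta\lambda^2)$ in $L^2$. By (F3) and interior estimates, the potential of the first term has gradient of $L^1$ norm $L^{CA}\lambda^5$ on our region. Taking $A'$ large proves (5.2).

Only $L^C$ discs of radius $\sqrt\lambda$ are needed to cover $\mathcal Z$. We use a partition of unity and recentre the frame on each of them. In total this changes $\sigma$ by $O(\eta\lambda^4)$ in mass. From now on we work in one such disc, in units where $\lambda=1$, and we put $R=e^{L/100}$. The smooth parts of $Z$ and $\mathcal P$ are $O(R^{-50})$. Errors $O(R^{-c})$ can be ignored, even after summing $L^C$ of them.

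### 5.2. Periods

Let $t=L^{-\gamma}$, where $\gamma>0$ is small.

**Lemma 5.2.** *Let $\Omega$ be a disc, or an annulus whose radii have ratio between $2$ and $L$, with radii in $[R^2/2,R^3]$. Let $\Omega^+$ be obtained by doubling the outer radius and halving the inner one. Suppose that $\nu(\Omega^+)\le L^{-11/10}$.*

*Then there are a function $E$ on $\Omega$, and a vector-valued function $\zeta$ on a cover of $\Omega$ of bounded degree, such that*
$$\sup E+\int_\Omega E\le t^{-C}\nu(\Omega^+)+R^{-c},\qquad|\Delta\zeta|+|\nabla\zeta|^2\le E,$$
*and, for every unit vector $e$,*
$$\mathsf D(e,e)\le t^{-C}\big(|\partial_e\zeta|^2+E^2+R^{-40}\big)\,dy+C\nu_{Ct}.$$

*Proof.* Let $E(y)$ be a large power of $1/t$ times the supremum, over the part of the fibre where $t^3\le r_q\le t^{-2}$, of
$$|\mathcal P|_{C^k}+|\alpha|_{C^k}+|Z|_{C^k}^2 .$$
The bound on $E$ follows from Lemma 4.3, (4.2), and (F3) applied to $\mathcal P$. Here we only use the components of $\mathcal P$ that do not involve $w$. Below, $O(E)$ absorbs powers of $1/t$.

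*The fibration.* On this region $y$ splits the metric to a high power of $t$. Fix a fibre. Each dyadic value of $r_q$ at which it is not a union of necks contributes a definite amount to $\int|\mathrm{Rm}|^2$ over a unit disc. By (F2), the fibre is therefore a union of boundedly many necks and boundedly many pieces of bounded geometry, as in [CN, §8]. Each such piece is close to a domain in a hyperkähler ALE orbifold.

Choose a level in $[t^2,t]$ that meets only necks. Cut the fibre along the constant mean curvature hypersurfaces at this level and at the level $1/t$. We get a compact manifold $F$, whose boundary components are spherical space forms. After shortening the necks, $F$ belongs to a compact family. So its Betti numbers are bounded, and its Hodge theoretic constants are $O(t^{-C})$. Its intersection form is negative definite, since hyperkähler ALE orbifolds have no self-dual $L^2$ harmonic forms.

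Average over the rays from two given points of $\Omega$, and use Cauchy–Schwarz. This joins the points by a path with
$$\int\sqrt E\le C\Big(L\int_\Omega E+\sup E\Big)^{1/2}\le t^{-C}L^{-1/20}.$$
Horizontal transport along this path moves $F$, with its collars, almost isometrically. The image stays in $\{r_q\ge ct^2\}$. Indeed, its collars remain almost flat annuli, and by (F1) these lie in necks of the same radius. So the corresponding pieces $F_y$ of all fibres form a fibre bundle over $\Omega$. Its monodromy preserves a definite lattice of bounded rank, and thus has bounded order. We pass to the cover on which it is trivial.

*The equation.* Let $T_1,T_2,T_3$ be the standard basis of $\mathfrak{su}(2)$, acting on the second factor of $V$. Define $2$-forms by $\omega_m(e,e')=\langle ee'\psi,\psi T_m\rangle$ for $e\perp e'$. Up to $O(E)$, with derivatives, they form an orthogonal basis of self-dual forms of the fibre.

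By (5.1), the quantities $Y_iv_j$, $\nabla_{v_i}\omega_m$ and $d\omega_m|_{F_y}$ are $O(E)$. Also
$$\theta_{mi}:=\mathcal L_{v_i}\omega_m|_{F_y}=\omega_m(Y_i\cdot,\cdot)+\omega_m(\cdot,Y_i\cdot)+O(E).$$
So $\theta_{mi}$ is closed and anti-self-dual up to $O(E)$, and $\sum_m|\theta_{mi}|^2$ is comparable to $|Y_i|^2$ up to $O(E^2)$.

Next, $\psi^*R\psi=d\alpha+\Psi*\Psi=O(E)$. By the symmetries of $\mathrm{Rm}$, the curvature is an anti-self-dual Weyl tensor of the fibre up to $O(E)$. The Ricci identity then gives $\sum_i\nabla_{v_i}Y_i=O(E)$, and so $\sum_i\mathcal L_{v_i}\theta_{mi}=O(E)$.

Fix a parallel integral basis of $H^2(F_y,\partial F_y;\mathbb R)$ with bounded Gram matrix. By definiteness, it is represented on every fibre by closed compactly supported forms $\xi_l$ of size $t^{-C}$. Extend them by local trivializations, and set
$$\zeta_{ml}=\int_{F_y}\omega_m\wedge\xi_l .$$
Different choices change $\zeta$ by $O(E)$ in $C^2$, so we can glue by a partition of unity. Then
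$$\partial_i\zeta_{ml}=\int\theta_{mi}\wedge\xi_l+O(E),\qquad\Delta\zeta=O(E).$$

*The last inequality.* Correct $\theta=\theta_{me}$ by $O(E)$ to make it closed. It is exact on the collars, so we can cut it off there. Since it is almost anti-self-dual,
$$\|\theta\|_2^2\le-2[\theta]^2+C\|\theta\|^2_{L^2(\text{collars})}+O(E^2).$$
The constant $C$ is scale invariant, and $-[\theta]^2\le C|\partial_e\zeta|^2+O(E^2)$. ∎

Write $\zeta=\zeta_1+\zeta_2$, where $\zeta_2$ is the Newtonian potential of $\Delta\zeta$. Up to $R^{-c}$, the harmonic function $\zeta_1$ has energy at most $t^{-C}\nu(\Omega^+)$, and
$$\int_\Omega\big(|\nabla\zeta_2|^2+E^2\big)\le t^{-C}L\,\nu(\Omega^+)^2\le t^{-C}L^{-1/10}\nu(\Omega^+).\tag{5.3}$$

### 5.3. Proof of Proposition 5.1

Test the third equation in (3.2) with $W(r)\,r\partial_r$. In polar coordinates this gives
$$\int W\,d\sigma=-\frac12\int rW'(r)\,d\big(\sigma+\mathsf D_{\rm tan}-\mathsf D_{\rm rad}\big).\tag{5.4}$$
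The error is $O(R^{-c})$ for the functions $W$ used below.

*Step 1: growing balls.* Start from disjoint discs covering $\mathcal Z$. Dilate them concentrically at unit exponential rate. When two touch, replace them by one disc that contains both and whose radius is the sum of their radii. Stop at time $L/200$. The union $\mathcal U$ of the final discs has total radius at most $R$.

There are at most $L^C$ mergers, and each point is swept at most once. Choose a smooth probability density on $[L/400,L/200]$ which is bounded by $C/L$, vanishes near the merging times, and has derivatives $O(L^C)$. Average (5.4) against it. For $0\le w\le1$ with $|\nabla w|\le CR^{-2}$, we get
$$\Big|\int w\,d\sigma\Big|\le\frac CL\int_{\mathcal U}w\,d\mathsf D+C\int_{\mathcal Z^c}w\,d|\sigma|+R^{-c}.\tag{5.5}$$
With (5.2), this proves the lower bound.

*Step 2: away from atoms.* Choose a maximal $2R^2$-separated set of points $a$ with $\nu(D_{R^2}(a))\ge L^{-11/10}$, and call them *atoms*. Lemma 5.2 applies to every disc of radius $R^2/2$ centred at distance more than $2R^2$ from the atoms. The set $\mathcal U$ has area $O(R^2)$, so $\zeta_1$ has negligible energy on it. By (5.3),
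$$\mathsf D\Big(\mathcal U\setminus\bigcup D_{3R^2}(a)\Big)\le t^{-C}L^{-1/10}|\nu|+C|\nu_{Ct}|+R^{-c},\tag{5.6}$$
where $|\cdot|$ denotes the mass in our localizing disc.

*Step 3: atoms.* Let $M=L^{1/10}$. Pick a dyadic $r\in[M^2R^2,R^3/M]$ uniformly at random. Call an atom $a$ *good* if
$$\nu\big(D_{4Mr}(a)\setminus D_{r/4M}(a)\big)<L^{-11/10}.$$
By (3.6), $\nu(D_{4R^3}(a))\le C/L$. So $a$ fails to be good with probability at most $CL^{-9/10}\log L$.

If $a$ is good, the annulus $\Omega_a^+$ associated with $\Omega_a=D_{Mr}(a)\setminus D_{r/M}(a)$ contains no atom. So the good atoms form clusters of diameter $O(r/M)$, at mutual distance at least $Mr$. Keep one atom $a$ from each cluster. Let $W_a$ be a radial cutoff equal to $1$ on $D_r(a)$ and supported in $D_{2r}(a)$.

Apply Lemma 5.2 on $\Omega_a$. In the Fourier expansion of $\zeta_1$, the constant and logarithmic terms have no tangential derivative. All other terms decay by $M^{-c}$ towards the middle of the annulus. Drop $-\mathsf D_{\rm rad}$ from (5.4), and use (5.3). This gives
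$$\int W_a\,d\sigma\le t^{-C}L^{-c}\nu(\Omega_a^+)+C\nu_{Ct}(\Omega^+_a)+\text{(a term in }\sigma\text{ on }D_{2r}(a)\setminus D_r(a)).\tag{5.7}$$
The last term is $\int w\,d\sigma$ for $w=-\frac12rW_a'$, and we estimate it by (5.5).

A point of $\Omega_a^+$ is at distance between $r/8M$ and $2Mr$ from the set of atoms. So it occurs for only $O(\log L)$ values of $r$. Hence the expected sum over $a$ of the first two terms in (5.7) is at most
$$\frac{C\log L}L\big(t^{-C}L^{-c}|\nu|+|\nu_{Ct}|\big).$$

Finally, apply (5.5) to $f(1-\sum W_a)$ and to the last terms in (5.7). These weights vanish near the good atoms. The part of $\mathcal U$ away from all atoms is covered by (5.6). The part near the other atoms has expected mass at most $L^{-1/2}|\nu|$.

Sum over the localizing discs, use (4.4) and (5.2), and choose $\gamma$ small. This gives the upper bound. ∎

## 6. Orbifold singularities

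### 6.1. Unique continuation

**Theorem 6.1.** *Let $p$ be a singular ADE point such that $\mathfrak b(B_r(p))=O(r^m)$ for every $m$. Then $p\in X^{\rm orb}$.*

*Proof.* It suffices to show that $\mathfrak b$ vanishes near $p$. We can then let $\lambda\to0$ in Lemma 2.3, and the metrics $g^0$ converge to a smooth orbifold metric.

*The base.* Fix the harmonic map $y$ of one frame, with $y(p)=0$. Call a disc of radius $s$ *admissible* if, for every $r\ge s$, the ball of radius $r$ over its centre is thin with bubble size at most $r^{m_0}$. Here $m_0$ is large and fixed.

Along admissible scales, consecutive smooth parts agree up to $r^{m_0/2}$ in $C^k$, by Lemma 2.4. So they are uniformly bounded. Each admissible disc therefore carries a $Cs$-frame whose coordinates are affine functions of $y$. Glue the metrics induced on the axis, one dyadic scale after another. This gives one $C^3$ metric that agrees with each of them up to $O(s)$. Let $\xi$ be isothermal coordinates for it, centred at $0$.

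Put $t=-\log|\xi|$, and let $e^{-L(t)}$ be the bubble size over $\{|\xi|\le e^{-t}\}$. Consider the statement
$$L(t)\ge\tau^{1/2}+\tau(t-t_\tau)\quad\text{for all }t\ge t_\tau .\tag{$H_\tau$}$$
By hypothesis it holds for a large $\tau_0$ and a large $t_{\tau_0}$. We show that $(H_{\tau_0}),(H_{2\tau_0}),\dots,(H_\tau)$ imply $(H_{2\tau})$, with $t_{2\tau}=t_\tau+\tau^{-1/2}$. Since the $t_\tau$ stay bounded, this proves the theorem.

*The global measures.* These inequalities, together with $L(t)/t\to\infty$, show that discs of radius $s=|\xi|/\tau$ are admissible for $t\ge t_\tau+C/\tau$. Glue their measures $\mathsf H,\mathsf B,\mathsf D_{ij}$ by a partition of unity, taking them to be zero where the bubble size vanishes. Set $\sigma=\Delta\mathsf H-2\mathsf D$ and $\mathsf N=\mathsf D+\sigma$.

Let $\Lambda(\xi)$ be the fourth power of the bubble size at scale $Cs$. By the comparison of frames, (3.2) and the inequality $\sigma\le0$ hold at scale $s$ with errors of relative size $C\bar\eta\Lambda$, where
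$$\bar\eta(t)=e^{-t}/\tau+\big(\tau^{1/2}+\tau(t-t_\tau)\big)^{-1-c}.$$

*The Carleman estimate.* Define $\Phi$ by $\Phi(t_\tau)=0$, $\Phi'(t_\tau)=10\tau$ and $\Phi''=A\tau^2\bar\eta$, with $A$ a large constant. Because $c>0$, we have $\Phi'\le11\tau$. Let $w$ be $e^{2\Phi}$ times an increasing cutoff in a layer of width $C/\tau$ at $t_\tau$. Let $W=\int_{-\infty}^tw$, so that $W\le w/4$.

Let $h$ and $\mathsf p$ be the pushforwards of $|\xi|^{-2}\mathsf H$ and $\mathsf D_{\rm rad}$ to the $t$-line. Test the third equation in (3.2) with $W\xi$, and use the second. This gives
$$\int w\,(4\mathsf p-h'')=\int(w-4W)\,d\sigma\le0,$$
up to $C\tau^2\int\bar\eta\,e^{2\Phi}\Lambda$. Integrals of $\Lambda$ are taken on the cylinder, and they converge by hypothesis.

By positivity and the first equation in (3.2), $\mathsf p\ge-\Phi'h'-\Phi'^2h$ up to the same errors. Outside the layer,
$$4(w\Phi')'-4\Phi'^2w-w''=2\Phi''w .$$
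Integrating by parts, we obtain
$$\int\Phi''w\,h\le C\tau^2\int\bar\eta\,e^{2\Phi}\Lambda+C\tau e^{-4L(t_\tau)} .$$
By Lemma 3.5, we may replace $h$ by $c\Lambda$ on the left. For $A$ large, the first term on the right is then absorbed. Since $\Phi''\ge\tau e^{-t}$, it follows that
$$e^{-4L(t)}\le C\tau\,e^{t-4L(t_\tau)}\,e^{-20\tau(t-t_\tau)} .$$
This implies $(H_{2\tau})$. ∎

### 6.2. Proof of Theorem A

By the stratification theorem, we need only consider ADE points of density $1/d$, for an integer $d\ge2$. Let $S$ be the set of such points outside $X^{\rm orb}$. By Theorem 6.1 and a countable decomposition, we may assume that, for a fixed $m$, every $q\in S$ satisfies
$$\mathfrak b(B_r(q))\ge r^m\quad\text{for arbitrarily small }r.\tag{6.1}$$

Fix $s>1$ and a large $M$. After a further countable decomposition, we may assume two things at all points of $S$ and all scales below some $r_0$. First, the volume ratios are as close to $1/d$ as we wish. Second, the balls stay a definite distance from the cones $C_\Gamma$ that have no parallel spinor.

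**Claim.** *If $q\in S$, $r\le r_0$ and $\mathfrak b(B_{Cr}(q))\le M\,\mathfrak b(B_{2r}(q))$, then $S\cap B_r(q)$ is covered by balls centred in $S$ with $\sum r_i^s\le(r/2)^s$.*

*Proof.* Suppose that this fails along a sequence of balls, rescaled to unit size, whose volume ratios tend to $1/d$. The limit is a cone, and the points of $S$ accumulate only at its vertices. If the cone does not split off $\mathbb R^2$, its vertices lie on a line, and the covering exists.

So the limit is some $C_\Gamma$ with a parallel spinor. We then have frames with $\varepsilon,\lambda\to0$. By Propositions 3.3 and 5.1, the measures divided by $\lambda^4$ converge to a positive semidefinite solution of
$$\nabla\mathsf H=2\mathsf B,\qquad\Delta\mathsf H=2\mathsf D,\qquad\partial_j\mathsf D_{ij}=\tfrac12\partial_i\mathsf D .\tag{6.2}$$
By Lemma 3.5 and the doubling assumption, $\mathsf H\ne0$.

These are the identities behind Almgren's frequency function. They make the circle means of $\mathsf H$ log-convex in $\log r$, with equality only if $\mathsf H$ is homogeneous. Let $\mathcal N$ be the set of points where these means are $O(r)$. It is closed, and this property passes to limits under blow-up. A nonzero solution with constant $\mathsf H$ has no such point. Federer's dimension reduction therefore gives $\dim\mathcal N\le1$.

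It remains to compare $S$ with $\mathcal N$. At a point of $S$, the limit $\mathbb R^2\times N$ at scale $\lambda$ has a point of density $1/d$. So $N$ is the flat cone. The limit of $\delta U$ is then the Hessian of a harmonic function and decays, so it is zero. By Lemma 2.4(c), $h(y,K\lambda)=o(\lambda^4)$ for each fixed $K$.

Fix a small $r_1$. Consider the points $y$ with $\nu(D_{r'}(y))>r'\lambda^4$ for some $r'\in[\lambda,r_1]$. They are covered by discs with $\sum r_i^s\le Cr_1^{s-1}$. At the other points of $S$, (3.5) gives
$$h(y,r')\le(Cr'+o(1))\lambda^4\quad\text{for }r'\le r_1 .$$
So these points accumulate in $\mathcal N$. A finite cover of $\mathcal N$ with small $\sum r_i^s$ now gives the required covering, a contradiction. ∎

We build a tree of balls centred in $S$. A ball that satisfies the hypothesis of the Claim is replaced by the covering that the Claim provides. Any other ball is called *bad*, and is replaced by at most $C$ balls of half its radius. Let $k(B)$ be the number of bad ancestors of $B$. Then $\sum C^{-k(B)}r_B^s$ is uniformly bounded over families in which no ball is an ancestor of another.

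Take $q\in S$ and a scale $r$ as in (6.1). Let $B$ be the first ball of radius at most $r$ on a branch containing $q$. Each bad ancestor forces the bubble size at $q$ to drop by a factor $M$ over boundedly many dyadic scales. Hence
$$k(B)\le\frac{Cm}{\log M}\,\log\frac1r .$$
So $S$ has arbitrarily fine covers with $\sum r_B^{\,s+Cm/\log M}$ bounded. Letting $M\to\infty$ and $s\to1$ gives $\dim_{\mathcal H}S\le1$. ∎

Corollary B follows, since $X^{\rm orb}$ is open.
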